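\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\Bl}{\operatorname{Bl}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\sD}{{\mathcal D}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sH}{{\mathcal H}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sW}{{\mathcal W}}
\newcommand{\A}{{\mathbb A}}
\renewcommand{\L}{{\mathbb L}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\lci}{l.c.i.\ }

\begin{document}
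\setcounter{tocdepth}{1}

\title{Deformation equivalence and algebraic cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that two non-empty projective local complete intersection schemes of the same dimension over a field of characteristic zero are joined by a chain of flat projective families of such schemes if and only if they have the same Chern numbers. Likewise, two surjections of positive relative dimension from smooth projective varieties to a smooth projective variety $T$ are joined by such a chain over $T$ if and only if they have the same class in the algebraic cobordism of $T$.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A basic result on algebraic cobordism, due to Levine and Morel \cite{LM}, is the isomorphism $\L_*\cong\Omega_*(k)$ with the Lazard ring, for $k$ a field of characteristic zero. It implies that smooth projective varieties $X$ and $X'$ have the same class in $\Omega_*(k)$ exactly when they have the same Chern numbers. In topology, the corresponding theorem of Milnor and Novikov produces an actual cobordism between two manifolds. The algebraic theorem gives less. In its most geometric form, due to Levine and Pandharipande \cite{LP}, it writes the formal difference $[X]-[X']$ as a sum of double point relations, in which auxiliary varieties occur with both signs. The notion one would try first, that of being smooth fibers of one family, preserves Hodge numbers and is set aside at the start of \cite{LP}.

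The intersection theory of \cite[chapter 6]{LM}, reworked by Levine in \cite{Lev}, assigns a cobordism class to each projective local complete intersection (l.c.i.) scheme. This suggests repairing the first notion by enlarging the class of fibers. Call two projective \lci schemes {\em deformation equivalent} if they are joined by a finite chain of flat projective families over open subschemes of $\A^1$, all of whose fibers are \lci schemes. The cobordism class is an invariant of this relation, and one may ask if it is the only one.

We show that it is. For each $n\ge1$, theorem~\ref{thm:Main} gives a bijection
\[
\left\{\begin{array}{c}\text{non-empty projective \lci schemes}\\ \text{of pure dimension }n\end{array}\right\}\Big/\text{deformation}\ \xrightarrow{\ \sim\ }\ \L_n .
\]
In particular, {\em two such schemes are deformation equivalent if and only if they have the same Chern numbers}. No auxiliary variety is added and no group completion is taken. Thus every fake projective plane is deformation equivalent to $\P^2$, and any two projective Calabi--Yau threefolds with the same Euler number are deformation equivalent. The theorem also holds for schemes equipped with a vector bundle.

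There is a relative version, theorem~\ref{thm:Relative}. Let $T$ be a smooth projective variety, and let $X\to T$, $X'\to T$ be surjections from smooth projective varieties of dimension $n>\dim T$. Then {\em $X$ and $X'$ are deformation equivalent over $T$ if and only if}
\[
[X\to T]=[X'\to T]\quad\text{in }\Omega_n(T).
\]

The first result is an \lci analogue of Hartshorne's connectedness theorem \cite{Har}, with the Chern numbers in place of the Hilbert polynomial; here the polarization may change along the chain. Singular generators for cobordism have been used before in the derived setting. Lowrey and Sch\"urg \cite{LS} present $\Omega_*$ by quasi-smooth derived schemes and prove an ``algebraic Spivak theorem'', which Annala \cite{Ann} has extended to other bases. These presentations use formal differences, and impose the formal group law or a double point relation. Elmanto, Hoyois, Khan, Sosnilo and Yakerson \cite{EHKSY} describe the infinite loop space of $MGL$ as a group completion of the stack of finite flat \lci schemes, and ask for a counterpart in positive dimension. Our results give a counterpart on the level of equivalence classes, in which neither derived schemes nor group completion are needed. We do not treat higher homotopy groups.

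Throughout, $k$ is a field of characteristic zero and schemes are quasi-projective over $k$. Besides standard facts about regular embeddings \cite{Fulton}, we use the results of \cite{LM, LP, LeeP} recalled in section~\ref{sec:Completion}. We also use Hironaka's theorems \cite{Hir} in the following form: a rational map from an integral scheme to a projective scheme becomes a morphism after a sequence of blowups along smooth, nowhere dense centers.

In section~\ref{sec:Classes} we define the monoid of deformation classes. In section~\ref{sec:DP} we show that the double point relation is a composite of two deformations. Section~\ref{sec:Split} contains the main construction, which deforms an arbitrary \lci scheme until it splits off a connected component of a prescribed form. In section~\ref{sec:Linkage} we compare an \lci scheme with a complete intersection containing it; this is in the spirit of the use of linkage and blowups to smooth algebraic cycles, as in \cite{Hir2, KV}. Section~\ref{sec:Completion} identifies the group completion of the monoid with algebraic cobordism. In section~\ref{sec:Cancel} we show that every auxiliary scheme can be borrowed from the scheme being deformed, following the pattern of Zylev's cancellation theorem for scissors congruence (see \cite{Sah}). The classification theorems are proved in section~\ref{sec:Main}.

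As in Hartshorne's theorem, our chains pass through non-reduced schemes. They also pass through disconnected ones, even when both ends are smooth and connected. We make no claim about the finer relation obtained by allowing only reduced fibers.

\section{Deformation classes}\label{sec:Classes}

\subsection{Local complete intersections}
An {\em \lci scheme} is a $k$-scheme of pure dimension that is a local complete intersection over $k$. It may be non-reduced, disconnected or empty. Closed subschemes {\em meet properly} if the codimension of their intersection is at least the sum of their codimensions. We use the following standard facts, often without comment.

\smallskip\noindent
(L1) Let $W$ be an \lci scheme of dimension $m$, and let $V\subset W$ be a closed subscheme, locally defined by $c$ equations, with $\dim V\le m-c$. Then $V$ is regularly embedded and is an \lci scheme of dimension $m-c$. Suppose instead that $W$ is flat over a smooth curve with \lci fibers of dimension $m$, and that the dimension bound for $V$ holds in each fiber. Then $V$ is flat over the curve with \lci fibers.

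\smallskip\noindent
(L2) Let $Z\subset W$ be regularly embedded of positive codimension in an \lci scheme. Then $\Bl_ZW$ is an \lci scheme. If $V\subset W$ is regularly embedded and meets $Z$ properly, its inverse image in $\Bl_ZW$ is $\Bl_{V\cap Z}V$.

\smallskip\noindent
(L3) A general section of a globally generated bundle of rank $c$ vanishes in codimension at least $c$ on each of finitely many given subvarieties.

\smallskip
For a nowhere dense closed subscheme $Z\subset Y$, let $M(Y,Z)\to\A^1$ be the deformation to the normal cone, that is, the blowup of $Y\times\A^1$ along $Z\times0$ \cite[\S5.1]{Fulton}. It is flat over $\A^1$. Its fiber over $0$ is the sum of two Cartier divisors, namely $\Bl_ZY$ and the exceptional divisor, and these meet in the exceptional divisor of $\Bl_ZY$. If $Z$ is a Cartier divisor, this fiber is obtained by gluing $Y$ and the projective completion of the normal bundle along $Z$.

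We write $\P(\sE)$ for the bundle of rank one quotients of $\sE$. The $\P^1$-bundle {\em with coordinates $x,y$ of types $L,L'$} is $\P(L^{-1}\oplus L'^{-1})$, with its tautological sections $x$ of $\sO(1)\otimes L$ and $y$ of $\sO(1)\otimes L'$. The canonical sections of effective Cartier divisors $A,B,C$ are written $a,b,c$. We usually omit pull-backs of line bundles and sections from the notation.

\subsection{The monoid of deformation classes}
Fix a projective $k$-scheme $T$ and a list of ranks $r_*=(r_1,\ldots,r_s)$, possibly empty. A {\em decoration} of a scheme $Y$ is a morphism $Y\to T$ together with vector bundles $E_i$ of rank $r_i$ on $Y$. A scheme mapping to a decorated scheme is given the pulled-back decoration.

\begin{definition}
An {\em $n$-cycle} is a decorated projective \lci scheme of dimension $n$. A {\em family} of $n$-cycles is a decorated scheme $W$ with a flat projective morphism to an open subscheme $U\subset\A^1$, whose fibers are \lci schemes of dimension $n$. {\em Deformation equivalence} is the equivalence relation generated by isomorphisms and by $W_t\sim W_{t'}$ for families $W$ and points $t,t'\in U(k)$. We write $[Y]$ for the class of $Y$. The classes form a commutative monoid $\sD_n(T)_{r_*}$ under disjoint union, whose zero is the empty scheme.
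\end{definition}

We drop $r_*$ if the list is empty, and write $\sD_n(k)_{r_*}$ if $T=\Spec k$. For classes $\alpha,\beta$ we write $\alpha\le\beta$ if $\beta=\alpha+\alpha'$ for some class $\alpha'$. This relation is transitive and compatible with sums.

Several operations can be applied to families and therefore respect $=$ and $\le$. These are composition with a morphism $T\to T'$, product with a fixed cycle, formation of direct sums and tensor products of the bundles, and replacing $Y$ with $\P(E_s)$. Also, a relation in $\sD_n(Y)$ gives a relation in $\sD_n(T)_{r_*}$ for each decoration of $Y$. A non-empty cycle is never equivalent to the empty one, since the image of a flat projective morphism is open and closed.

\begin{lemma}\label{lem:DimZero}
A $0$-cycle $Z$ of length $d$ has class $d[\Spec k]$ in $\sD_0(k)_{r_*}$.
\end{lemma}

\begin{proof}
The bundles on $Z$ are trivial and may be ignored. Embed $Z$ in $\A^m$, and let $\sH$ be the open subscheme of the Hilbert scheme of $\A^m$ parametrizing \lci subschemes of length $d$. Near $Z$ we have $Z=f^{-1}(0)$ for a flat quasi-finite morphism $f$ to $\A^m$, which is generically \'etale. Pull $f$ back to the completion at $0$ of a general line through $0$, and keep the components meeting $Z$. This gives a point of $\sH(k[[t]])$ with special fiber $Z$ and \'etale generic fiber.

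Consider tuples of polynomials $(\phi,g_1,\ldots,g_m)$ in one variable, with $\phi$ monic and separable of degree $d$ and $\deg g_i<d$, such that the $g_i$ embed $\{\phi=0\}$ in $\A^m$. They form an open subscheme $O$ of an affine space, with a morphism $O\to\sH$. An \'etale algebra over an infinite field has a primitive element, so our point of $\sH(k((t)))$ lifts to $O$. The $k[[t]]$-points of $\sH$ with special fiber $Z$ form a $t$-adically open subset of $\sH(k((t)))$, and $O(k(t))$ is dense in $O(k((t)))$. Hence there is a point of $O(k(t))$ whose image in $\sH$ is regular at $t=0$, with value $Z$. Thus $Z$ is equivalent to $\{\phi=0\}$ for some monic $\phi$ over $k$. A line of monic polynomials joins $\phi$ to a polynomial with $d$ distinct roots in $k$.
\end{proof}

\section{The double point relation}\label{sec:DP}

We show that the relation of \cite{LP} already holds in the monoid.

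\begin{proposition}\label{prop:DP}
Let $W\to U$ be a family of $n$-cycles with $0,1\in U$. Suppose that $W_0=A+B$, where $A$ and $B$ are effective Cartier divisors on $W$ that meet properly. Let $D=A\cap B$ and $P=\P(\sO_D\oplus\sO_D(A))$. Then
\[
[W_1]+[P]=[A]+[B].
\]
\end{proposition}

\begin{proof}
Let $L=\sO_W(A)$ and identify $\sO_W(B)$ with $L^{-1}$, so that $ab$ is the coordinate $t$ on $U$. Let $\P\to W$ be the $\P^1$-bundle with coordinates $x,y$ of types $L,\sO$. Its restriction to $D$ is $P$. Define $V\subset\P\times\A^1$ by
\[
ay^2-\epsilon xy-bx^2=0,
\]
where $\epsilon$ is the coordinate on $\A^1$. The map $V_\epsilon\to W$ has finite fibers, except over $D$ when $\epsilon=0$. So $V$ is flat over $\A^1$, with \lci fibers of dimension $n+1$. The formulas
\begin{equation}\label{eqn:uv}
u=\frac ax=\frac{\epsilon y+bx}{y^2},\qquad v=\frac by=\frac{ay-\epsilon x}{x^2}
\end{equation}
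define regular sections of $\sO(-1)$ and $\sO(-1)\otimes L^{-1}$ on $V$. They satisfy
\[
a=xu,\qquad b=yv,\qquad yu-xv=\epsilon .
\]

Let $C\subset V$ be defined by $uv=0$. As $t=xyuv$, $C$ lies over $W_0$ and is projective over $\A^1$. For $\epsilon\ne0$, the sections $u$ and $v$ have no common zero. On $\{u=0\}$ the coordinate $x$ is invertible, and this subscheme is given by $a=0$, $y/x=-b/\epsilon$. It therefore maps isomorphically to $A$. In the same way $\{v=0\}\cong B$. The fiber $C_0$ is finite over $W_0\setminus D$, so it has dimension at most $n$. Thus $C$ is a family, and $[C_0]=[A]+[B]$.

On $V_0$ we have the regular section $z=a/x^2=b/y^2$ and the regular function $w=xyz$. They satisfy $u=xz$, $v=yz$ and $w^2=t$, so $C_0=\{zw=0\}$. Let $U'=\{s\in\A^1\mid s^2\in U\}$, and define $C'\subset V_0\times U'$ by
\[
z(w-s)=0.
\]
We have $t(t-s^2)=0$ on $C'$. This equation defines a subscheme of $U\times U'$ that is finite over $U'$, so $C'$ is projective over $U'$. For $s\ne0$, $C'_s$ is the disjoint union of $\{z=0\}$ and $\{w=s\}$. The first is $\{a=b=0\}=P$. The second is given by $ab=s^2$, $y/x=s/a$, and maps isomorphically to $W_{s^2}$. So $C'$ is a family with $C'_0=C_0$ and $C'_1=P\amalg W_1$.
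\end{proof}

\begin{corollary}\label{cor:Blowup}
Let $Y$ be an $n$-cycle and $Z\subset Y$ a nowhere dense closed subscheme. Suppose either that $Z$ is regularly embedded of pure codimension, or that $Z$ is smooth and $Y$ is an integral divisor in a smooth variety. Then
\[
[Y]+[P]=[\Bl_ZY]+[B],
\]
where $P$ and $B$ are cycles whose maps to $Y$ factor through $Z$. In the first case, $B$ is a projective bundle over $Z$ and $P$ is a $\P^1$-bundle over the exceptional divisor of $\Bl_ZY$.
\end{corollary}

\begin{proof}
The scheme $M(Y,Z)$ is an \lci scheme. In the first case this is (L2), and in the second it is an integral divisor in a smooth variety. Apply proposition~\ref{prop:DP} to it.
\end{proof}

\section{Splitting off a component}\label{sec:Split}

\subsection{Divisors with trivial normal bundle}
We begin with curves, using the classical degeneration of $\P^1\times\P^1$ to the Hirzebruch surface $\mathbb F_2$.

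\begin{lemma}\label{lem:Curves}
There are families of curves $C,C'\to\A^1$, each with a section through smooth points of the fibers, with the following properties. The fibers $C_0$ and $C_0'$ are isomorphic as pointed curves, $C_1\cong\P^1$, and $C'_1=E\amalg\P^1$, where $E$ is a smooth curve of genus one containing the marked point.
\end{lemma}

\begin{proof}
Let $\Sigma\subset\P^2\times\P^1\times\A^1$, with coordinates $(a:b:c)$, $(x:y)$, $\epsilon$, be defined by $ay^2-\epsilon cxy-bx^2=0$. It is a $\P^1$-bundle over $\P^1\times\A^1$. Define $u,v$ by \eqref{eqn:uv}, with $\epsilon c$ in place of $\epsilon$. For $\epsilon\neq0$, the map $((u:v),(x:y))$ is an isomorphism $\Sigma_\epsilon\to\P^1\times\P^1$, whose inverse is given by $(a:b:c)=(xu:yv:(yu-xv)/\epsilon)$. The surface $\Sigma_0$ has fiber coordinates $z=a/x^2=b/y^2$ and $c$.

Let $C\subset\Sigma$ be defined by $xu^3=yv^3$. Then $C_\epsilon\cong\P^1$ for $\epsilon\ne0$, and $C_0$ is defined by $z^3(x^4-y^4)=0$. Let $C'\subset\Sigma_0\times\A^1$ be defined by
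\[
z\left(z^2(x^4-y^4)-sc^2\right)=0.
\]
Then $C'_0=C_0$, and $C'_1$ is the disjoint union of $\{z=0\}\cong\P^1$ and the curve $E$ given by $(c/z)^2=x^4-y^4$. In both families we take the constant section $((1:1:0),(1:1))$. There $z\neq0$, $c=0$ and $x^4-y^4$ has a simple zero, so this is a smooth point of every fiber.
\end{proof}

\begin{lemma}\label{lem:Trivial}
Let $Y$ be a projective \lci scheme of dimension $n$, and let $\Gamma\subset Y$ be an effective Cartier divisor with trivial normal bundle. Then $[\Gamma\times\P^1]\le[Y]$ in $\sD_n(Y)$.
\end{lemma}

\begin{proof}
For a projective \lci curve $C$ with a smooth rational point $o$, let $Y_C$ be the Cartier divisor $\Gamma\times C+Y\times o$ on $Y\times C$. This construction takes families of pointed curves to families of $n$-cycles over $Y$. The scheme $Y_{\P^1}$ is obtained by gluing $Y$ and $\Gamma\times\P^1$ along $\Gamma$, so it is the special fiber of $M(Y,\Gamma)$. By lemma~\ref{lem:Curves},
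\[
[Y]=[Y_{\P^1}]=[Y_{E\amalg\P^1}]=[Y_E]+[\Gamma\times\P^1].\qedhere
\]
\end{proof}

A smooth variety of Picard number one and dimension at least two has no non-empty divisor with trivial normal bundle. Our next task is to create one by deformation.

\subsection{Twisted gluing}
A {\em frame} $(V,A,B,G)$ consists of a decorated \lci scheme $V$ of dimension $n+1$, a line bundle $G$ on $V$, and effective Cartier divisors $A,B$ on $V$ that are projective over $k$ and meet properly. Let $\P\to V$ be the $\P^1$-bundle with coordinates $x,y$ of types $G,\sO(A)$. For a section $g$ of $G|_B$, define $X(V,G,g)\subset\P$ by
\begin{equation}\label{eqn:Twist}
by=0,\qquad ax=gy.
\end{equation}
In the second equation we use a local lifting of $g$ to $V$. By the first equation, the choice of lifting does not matter.

\begin{lemma}\label{lem:Twist}
(1) $X(V,G,g)$ is an $n$-cycle, and its class is independent of $g$.\\
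(2) Let $F$ be an effective Cartier divisor on $V$ that meets each of $A$, $B$ and $A\cap B$ properly. Let $\Phi$ be the exceptional divisor of $M(V,F)$, let $V'$ be the special fiber, and let $A',B'\subset V'$ be the inverse images of $A,B$. Put $G'=\sO(2\Phi)|_{V'}$. Then $(V',A',B',G')$ is a frame, and for each section $g$ of $G'|_{B'}$ we have
\[
[X(V',G',g)]=[A+B].
\]
\end{lemma}

\begin{proof}
As a set, $X(V,G,g)$ is the union of the section $\{y=0\}$ over $A$ and the locus $\{ax=gy\}$ over $B$. Since $a$ vanishes on no component of $B$, both have dimension $n$. So $X(V,G,g)$ is an $n$-cycle by (L1). Replacing $g$ with $tg$, $t\in\A^1$, gives a family, which proves (1).

For (2), the map $V'\to V$ has one-dimensional fibers over $F$ and is an isomorphism elsewhere. The hypothesis on $F$ thus gives $\dim A',\dim B'\le n$ and $\dim A'\cap B'\le n-1$, so we have a frame. Now form the scheme \eqref{eqn:Twist} over $M(V,F)$, using the line bundle $\sO(2\Phi)$ and the zero section. This is a family over $\A^1$, with fibers $X(V',G',0)$ over $0$ and $X(V,\sO,0)$ over $1$. Finally, on $X(V,\sO,1)$ we have $y=ax$, so $x$ is invertible and $X(V,\sO,1)\cong A+B$. Now apply (1).
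\end{proof}

The point of (2) is that $G'$ deforms to the trivial bundle, but restricts to $\sO(2F)$ on $V\subset V'$.

\subsection{The main construction}
Let $Z$ be a scheme with a line bundle $H$. Let $\Pi(Z)\to Z$ be the $\P^1$-bundle with coordinates $a,p$ of types $\sO,H$. Let $\Theta(Z)$ be the special fiber of the deformation of $\Pi(Z)$ to the normal cone of the section $\{p=0\}$. The fibers of $\Theta(Z)\to Z$ are pairs of lines meeting in a point. The deformation from $\Pi(Z)$ to $\Theta(Z)$ is flat over $Z\times\A^1$ and commutes with base change in $Z$.

\begin{proposition}\label{prop:Key}
Let $Y$ be a projective \lci scheme of dimension $n$. Let $\Gamma$ and $\Delta$ be effective Cartier divisors on $Y$ that meet properly, and put $Z=\Gamma\cap\Delta$ and $H=\sO_Y(\Delta)$. Suppose that $\sO_Y(\Gamma)|_Z\cong H|_Z$. Then there is an $n$-cycle $Y'\to Y$ with $[Y']=[Y]$ in $\sD_n(Y)$, and an effective Cartier divisor $\Gamma'\subset Y'$, such that $\Gamma'\cong\Theta(Z)$ over $Y$ and $\sO_{Y'}(\Gamma')|_{\Gamma'}\cong H|_{\Gamma'}$.
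\end{proposition}

\begin{proof}
Let $V=M(Y,Z)$, with projection $\pi:V\to Y$. Write its special fiber as $A+B$, with $B$ the exceptional divisor. Then $[Y]=[A+B]$. The divisors
\[
F=\pi^*\Delta-B,\qquad F'=\pi^*\Gamma-B
\]
are effective; let $p,p'$ be their canonical sections. The sections $a,p,p'$ restrict to homogeneous coordinates on the $\P^2$-bundle $B\to Z$. In particular, they have no common zero on $B$, and $F$ meets $B$ and $A\cap B$ properly. Away from $B$, $F\cap A$ is $\Delta\setminus Z$, so $F$ also meets $A$ properly. The hypothesis on $Z$ gives
\begin{equation}\label{eqn:FF}
\sO(F)|_B\cong\sO(F')|_B.
\end{equation}

Form the frame $(V',A',B',G')$ of lemma~\ref{lem:Twist}(2). By (L2), $B'$ is obtained by gluing $B$ and a $\P^1$-bundle over $F\cap B$ along $F\cap B$. The line bundle $G'(-F')$ on $B'$ restricts to $\sO(2F-F')|_B$ on $B$, which is $\sO(F)|_B$ by \eqref{eqn:FF}. So we may view $p|_B$ as a section of $G'(-F')|_B$. It vanishes on $F\cap B$, and hence extends by zero to a section $q$ of $G'(-F')$ on all of $B'$. Put
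\[
Y'=X(V',G',qp').
\]
By lemma~\ref{lem:Twist}, $[Y']=[Y]$.

Let $\Gamma'$ be the subscheme of the $\P^1$-bundle over $V'$ defined by $x=b=p'=0$. It is contained in $Y'$, by \eqref{eqn:Twist}. It maps isomorphically to the inverse image of $B\cap F'$ in $V'$. Since $B\cap F'=\Pi(Z)$, with coordinates $a,p$, we have $\Gamma'\cong\Theta(Z)$ by (L2). In particular $\dim\Gamma'=n-1$.

The coordinate $y$ is invertible along $\Gamma'$. Also, $a$ and $q$ have no common zero on $\Gamma'$. Indeed, a point of $\Gamma'$ with $q=0$ maps to a point of $B$ with $p=p'=0$, and there $a\neq0$. So on a neighborhood of $\Gamma'$ in $Y'$ we have
\[
b=0,\qquad a\cdot(x/y)=q\,p',
\]
and $a,q$ generate the unit ideal. On this neighborhood, $p'/a$ and $(x/y)/q$ glue to a section $\gamma$ of $\sO(F'-A)$ with $p'=a\gamma$ and $x/y=q\gamma$. Thus $\Gamma'$ is the zero scheme of $\gamma$, and is a Cartier divisor by (L1). As $A+B$ is a principal divisor on $V$,
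\[
\sO(F'-A)\cong\sO(F'+B)=\pi^*\sO_Y(\Gamma).
\]
Since $\Gamma'$ maps to $Z$, this bundle restricts to $H$ on $\Gamma'$.
\end{proof}

\begin{corollary}\label{cor:Flag}
Let $Y\subset\P^N$ be a non-empty projective \lci scheme of dimension $n\ge1$, and let $H=\sO_Y(1)$. There is a flag $Y\supset Y_{n-1}\supset\cdots\supset Y_0$ of general hyperplane sections with the following property. For $0\le i\le n-1$ there is a cycle $Y^{(i)}\to Y$, with $[Y^{(i)}]=[Y]$ in $\sD_n(Y)$, containing an effective Cartier divisor $\Gamma_i$ with normal bundle $H$, such that $\Gamma_i$ is the $(n-1-i)$-fold fiber power of $\Theta(Y_i)$ over $Y_i$.
\end{corollary}

\begin{proof}
Take $Y^{(n-1)}=Y$ and $\Gamma_{n-1}=Y_{n-1}$. Suppose $Y^{(i)}$ and $\Gamma_i$ are given, with $i\ge1$. A general hyperplane cuts out $Y_{i-1}$ on $Y_i$, and pulls back to a Cartier divisor $\Delta$ on $Y^{(i)}$ that meets $\Gamma_i$ properly. We have $\Gamma_i\cap\Delta=\Gamma_i\times_{Y_i}Y_{i-1}$. Now apply proposition~\ref{prop:Key}.
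\end{proof}

\section{Linkage}\label{sec:Linkage}

Call an $n$-cycle {\em ruled} if it is a projective bundle $\P(\sE)$ over an $m$-cycle with $m<n$, with the pulled-back decoration. In this section we fix a commutative monoid $Q$ and a homomorphism
\[
\nu:\sD_n(T)_{r_*}\to Q
\]
that vanishes on ruled cycles. We do not assume that $Q$ is a group. By corollary~\ref{cor:Blowup}, $\nu$ is invariant under blowing up a regularly embedded center of pure positive codimension.

\subsection{Complete intersections}
The first lemma is a version of the extended double point relation of \cite{LP}.

\begin{lemma}\label{lem:Add}
Let $A,B,C$ be effective Cartier divisors on an $(n+1)$-cycle $W$, with $\sO(C)\cong\sO(A+B)$. Suppose that $A$ meets $B$ properly and that $C$ meets $A\cap B$ properly. Then $\nu(C)=\nu(A)+\nu(B)$.
\end{lemma}

\begin{proof}
Let $\P\to W$ be the $\P^1$-bundle with coordinates $x,y$ of types $\sO(A),\sO(C)$. Define $\sW\subset\P\times\A^1$ by
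\[
ay=cx,\qquad ty=bx.
\]
For $t\neq0$ we have $\sW_t\cong\{ab=tc\}\subset W$. For general $t$ this is a Cartier divisor, equivalent to $C$ by way of the pencil spanned by $ab$ and $c$.

The section $\beta=t/x=b/y$ is regular on $\sW$, and $t=x\beta$. We have $\{x=0\}\cong A$. The subscheme $\{\beta=0\}$ is given by $t=b=0$, $ay=cx$, so it is the blowup $\tilde B$ of $B$ along $A\cap B\cap C$. Thus $\sW$ is a family over a neighborhood of $0$, and $\sW_0$ is the sum of the Cartier divisors $A$ and $\tilde B$, which meet in $A\cap B$. Proposition~\ref{prop:DP} gives $\nu(C)=\nu(A)+\nu(\tilde B)=\nu(A)+\nu(B)$.
\end{proof}

Let $W$ be an $(n+j)$-cycle with globally generated line bundles $L_1,\ldots,L_j$. The tuples of sections of the $L_i$ whose common zero scheme has dimension at most $n$ form a non-empty open subscheme of an affine space. Any two $k$-points of this space lie on a line, so all these zero schemes are deformation equivalent. We write
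\[
\la L_1,\ldots,L_j\ra_W\in Q
\]
for their common image under $\nu$. Inside the brackets, $L^i$ stands for $i$ entries equal to $L$.

\begin{lemma}\label{lem:Symbol}
(1) If $W'$ is the blowup of $W$ along a regularly embedded center of pure positive codimension, then $\la L_1,\ldots,L_j\ra_{W'}=\la L_1,\ldots,L_j\ra_W$.\\
(2) If $L_1\cong\sO(A+B)$, with $A,B$ effective Cartier divisors that meet properly, then
\[
\la L_1,\ldots,L_j\ra_W=\la L_2,\ldots,L_j\ra_A+\la L_2,\ldots,L_j\ra_B.
\]
In particular, the symbol is additive in each globally generated entry.
\end{lemma}

\begin{proof}
A general complete intersection meets the center properly, so (1) follows from (L2) and the invariance of $\nu$ under blowups. For (2), cut $W$ by general sections of $L_2,\ldots,L_j$ and apply lemma~\ref{lem:Add}, with $C$ general in $|L_1|$.
\end{proof}

\begin{lemma}\label{lem:ProjBundle}
Let $Z$ be an $m$-cycle with $m\le n$, and let $\sE$ be a globally generated bundle on $Z$ with $\dim\P(\sE)=n+j$, $j\ge0$. Let $\xi=\sO(1)$. Then $\la\xi^j\ra_{\P(\sE)}$ equals $\nu(Z)$ if $m=n$, and equals $0$ if $m<n$.
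\end{lemma}

\begin{proof}
We use induction on $j$. If $j=0$, then $\P(\sE)$ is $Z$ if $m=n$ and is ruled if $m<n$.

Suppose $j>0$. The zero scheme of a general section of $\sE$ is empty or regularly embedded of codimension equal to the rank. Let $Z'\to Z$ be its blowup, with exceptional divisor $F$. The section makes $\sO(F)$ a subbundle of $\sE_{Z'}$; let $\sE'$ be the quotient. The corresponding section of $\xi$ on $\P(\sE_{Z'})$ has divisor $\P(\sE')+\P(\sE_F)$, and the two terms meet properly. By lemma~\ref{lem:Symbol},
\[
\la\xi^j\ra_{\P(\sE)}=\la\xi^j\ra_{\P(\sE_{Z'})}=\la\xi^{j-1}\ra_{\P(\sE')}+\la\xi^{j-1}\ra_{\P(\sE_F)}.
\]
By induction the last term vanishes. The term before it is $\nu(Z')=\nu(Z)$ if $m=n$, and is $0$ otherwise.
\end{proof}

\subsection{The residual scheme}
We write $\Sing Y$ for the non-smooth locus of $Y$.

\begin{proposition}\label{prop:Link}
Let $S$ be a smooth $(n+j)$-cycle, $j\ge1$, and let $Z\subset S$ be a closed \lci subscheme of dimension $n$, with ideal sheaf $\sI$. Let $H$ be a line bundle such that $H$ and $\sI\otimes H$ are globally generated. Then there is an $n$-cycle $R$ with
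\[
\la H^j\ra_S=\nu(Z)+\nu(R),
\]
such that $R$ is smooth or $\dim\Sing R<\dim\Sing Z$.
\end{proposition}

\begin{proof}
Let $\tilde S=\Bl_ZS$, with exceptional divisor $F$. The line bundle $\xi=H(-F)$ is globally generated. We have $F=\P(\sE)$, where $\sE=\sI/\sI^2\otimes H$ is globally generated, and $\xi|_F=\sO(1)$. Write $H=\sO(F+B)$ with $B$ general in $|\xi|$. For $1\le i\le j$, lemma~\ref{lem:Symbol}(2) gives
\[
\la H^i,\xi^{j-i}\ra_{\tilde S}=\la H^{i-1},\xi^{j-i}\ra_F+\la H^{i-1},\xi^{j-i+1}\ra_{\tilde S}.
\]
The first term on the right is $\la\xi^{j-i}\ra_{\P(\sE_{Z'})}$, where $Z'$ is the intersection of $Z$ with $i-1$ general members of $|H|$. By lemma~\ref{lem:ProjBundle}, it is $\nu(Z)$ for $i=1$ and $0$ for $i>1$. Together with lemma~\ref{lem:Symbol}(1), this gives
\[
\la H^j\ra_S=\la H^j\ra_{\tilde S}=\nu(Z)+\la\xi^j\ra_{\tilde S}.
\]

Let $R$ be the intersection of $j$ general members of $|\xi|$. The singular locus of $\tilde S$ lies in the part of $F$ over $\Sing Z$, which has dimension $\dim\Sing Z+j-1$. By Bertini's theorem, $\Sing R\subset R\cap\Sing\tilde S$. By (L3), this set is empty or has dimension less than $\dim\Sing Z$.
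\end{proof}

\section{The group completion}\label{sec:Completion}

We write $\sD_n(T)^+_{r_*}$ for the group completion of $\sD_n(T)_{r_*}$. The next result is an analogue of the algebraic Spivak theorem of \cite{LS}, for flat families of ordinary schemes.

\begin{proposition}\label{prop:Smooth}
Let $T$ be smooth and projective, of pure dimension. Then $\sD_n(T)^+_{r_*}$ is generated by the classes of smooth cycles.
\end{proposition}

\begin{proof}
We use induction on $n$, for all $r_*$ at once. Let $Q$ be the quotient of $\sD_n(T)^+_{r_*}$ by the subgroup generated by smooth cycles, and let $\nu$ be the canonical map. Given a ruled cycle $\P(\sE)\to Z$, add $\sE$ to the decoration of $Z$. By induction the class of $(Z,\sE)$ is a combination of smooth classes, hence so is the class of $\P(\sE)$. Thus $\nu$ vanishes on ruled cycles.

Let $Z$ be an $n$-cycle, and choose an embedding $Z\subset\P^N$. A suitable twist of each bundle $E_i$ is pulled back from a Grassmannian. So $Z$ embeds, with positive codimension, in a product $S$ of $T$, $\P^N$ and Grassmannians, in such a way that its decoration extends to $S$. For $H$ sufficiently ample, proposition~\ref{prop:Link} applies, and $\la H^j\ra_S=0$ by Bertini's theorem. Hence $\nu(Z)=-\nu(R)$. Induction on $\dim\Sing Z$ gives $\nu(Z)=0$.
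\end{proof}

We recall the results on cobordism that we need. Let $W$ be smooth of pure dimension $n+1$, with a projective morphism $W\to T\times\P^1$. Suppose that the fiber $W_0$ is the sum of two smooth divisors $A,B$ meeting transversely, and that $\zeta\in\P^1(k)$ is a regular value. With $P$ as in proposition~\ref{prop:DP}, the associated {\em double point relation} is $[W_\zeta]-[A]-[B]+[P]$. The group $\omega_n(T)$ is the group completion of the monoid of isomorphism classes of smooth $n$-cycles, modulo these relations. The group $\omega_{n,r}(k)$ is defined in the same way for $T=\Spec k$, with a vector bundle of rank $r$ on each cycle and on $W$.

\smallskip\noindent
(C1) The theory $\Omega_*$ has functorial pull-backs for \lci morphisms, which commute with projective push-forward in Tor-independent cartesian squares \cite[chapters 6, 7]{LM}, \cite{Lev}. For $U\subset\A^1$ open, the pull-back $\Omega_n(T)\to\Omega_{n+1}(T\times U)$ is surjective, by homotopy invariance and localization \cite[chapter 3]{LM}.

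\smallskip\noindent
(C2) The canonical maps $\omega_n(T)\to\Omega_n(T)$ and $\L_n\to\Omega_n(k)$ are isomorphisms \cite[theorem 1]{LP}, \cite[theorem 4.3.7]{LM}.

\smallskip\noindent
(C3) For each $r\ge0$, $\omega_{*,r}(k)$ is a free module over $\omega_*(k)=\L_*$, and the Chern numbers of pairs $(Y,E)$ are injective on $\omega_{n,r}(k)\otimes\Q$ \cite[theorems 2, 4]{LeeP}. As $\L_*$ is torsion-free, they are injective on $\omega_{n,r}(k)$.

\smallskip
An \lci scheme $Y\subset\P^N$ has a virtual tangent bundle $T_Y=T_{\P^N}|_Y-N_{Y/\P^N}$. The {\em Chern numbers} of a pair $(Y,E)$ are the degrees, on the fundamental cycle of $Y$, of the monomials of weight $\dim Y$ in the Chern classes of $T_Y$ and $E$. In a family, the virtual relative tangent bundle restricts to $T_{W_t}$ on each fiber. So the Chern numbers are deformation invariants, by conservation of number \cite[\S10.2]{Fulton}. We let $1_Y\in\Omega_*(Y)$ be the pull-back of $1\in\Omega_0(k)$.

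\begin{theorem}\label{thm:Completion}
(1) For $T$ smooth and projective, of pure dimension, the map $[f:Y\to T]\mapsto f_*(1_Y)$ is an isomorphism $\sD_n(T)^+\to\Omega_n(T)$.\\
(2) The natural map $\omega_{n,r}(k)\to\sD_n(k)^+_r$ is an isomorphism, and the Chern numbers are injective on $\sD_n(k)_r^+$.
\end{theorem}

\begin{proof}
In a double point relation we may assume $\zeta\ne0$, since the relation is trivial otherwise. Discard the components of $W$ that map to a point of $\P^1$, and choose the coordinate so that $\zeta=1$. Then proposition~\ref{prop:DP} applies. We thus have homomorphisms
\[
\omega_n(T)\to\sD_n(T)^+,\qquad \omega_{n,r}(k)\to\sD_n(k)_r^+,
\]
and they are surjective by proposition~\ref{prop:Smooth}. The Chern numbers factor through the second map, so (2) follows from (C3).

For (1), let $f:W\to T\times U$ be a family, and let $p:T\times U\to T$ be the projection. By (C1), $f_*(1_W)=p^*\alpha$ for some $\alpha\in\Omega_n(T)$. Since $W$ is flat over $U$, restricting to $T\times t$ gives $f_{t*}(1_{W_t})=\alpha$ for all $t\in U(k)$. So the map in (1) is well defined. Its composition with the surjection $\omega_n(T)\to\sD_n(T)^+$ is the isomorphism of (C2), which proves (1).
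\end{proof}

\section{Cancellation}\label{sec:Cancel}

In this section $\nu$ will take values in the monoid $\{0,\infty\}$, with $\infty+\infty=\infty$. Suppose a set of classes contains $0$, and contains $\alpha+\beta$ exactly when it contains both $\alpha$ and $\beta$. Then it is the kernel of a unique homomorphism to $\{0,\infty\}$.

\subsection{An upper bound}
Let $I_m=(\P^1)^m$. Let $T$ be smooth and projective of pure dimension $d$, with a very ample bundle $\sO_T(1)$ and a flag $T=T_d\supset\cdots\supset T_0$ of smooth hyperplane sections. Put
\[
J_n(T)=\coprod_{i\le\min(n,d)}T_i\times I_{n-i},
\]
decorated with trivial bundles. Thus $J_n(\Spec k)=I_n$, and $[J_m(T)\times I_{n-m}]\le[J_n(T)]$ for $m\le n$.

\begin{proposition}\label{prop:Bound}
For each $\alpha\in\sD_n(T)_{r_*}$ there is an $N$ with $\alpha\le N[J_n(T)]$.
\end{proposition}

\begin{proof}
Call $\alpha$ {\em bounded} if there is such an $N$. We use induction on $n$, for all $T$ and $r_*$ at once.

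\smallskip\noindent
{\em Step 1: Projective bundles.} Let $\P(\sE)$ be ruled over an $m$-cycle $Z$. Applying the induction hypothesis to $(Z,\sE)$ gives
\begin{equation}\label{eqn:Ruled}
[\P(\sE)]\le N[J_m(T)\times\P^{n-m}].
\end{equation}
In particular, $\P^1$-bundles are bounded.

\smallskip\noindent
{\em Step 2: Products of projective spaces.} Let $Y$ be a product of projective spaces of total dimension $m\le n$, decorated with direct sums of line bundles. We claim that $[Y]\le N[I_m]$ in $\sD_m(k)_{r_*}$ for some $N$. By induction we may assume $m=n\geq1$.

Suppose that $Y$ has at least two factors of positive dimension. Each line bundle on $Y$ is an external product. The claim follows by applying the induction hypothesis to each factor, decorated with the list of line bundles that occur.

Suppose that $Y=\P^n$. Let $W=M(I_n,o)$ for a rational point $o$, with exceptional divisor $B\cong\P^n$. The bundle $\sO(-B)$ restricts to $\sO(1)$ on $B$ and is trivial on $W_1$. So the decoration of $B$ extends to a decoration of $W$ that is trivial on $W_1=I_n$. Proposition~\ref{prop:DP} gives $[B]\le[I_n]+[P]$ for a $\P^1$-bundle $P$, which is bounded by step 1. This proves the claim.

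By the claim and \eqref{eqn:Ruled}, all ruled cycles are bounded. So section~\ref{sec:Linkage} applies to the homomorphism $\nu$ to $\{0,\infty\}$ whose kernel is the set of bounded classes.

\smallskip\noindent
{\em Step 3: The general case.} Let $Z$ be an $n$-cycle. Suppose that one of its bundles has rank at least two. Blow up the zero scheme of a general section of a globally generated twist of this bundle. On the blowup, the bundle has a line subbundle, and scaling the extension class deforms it to a direct sum. Neither operation changes $\nu(Z)$. So we may assume that all the bundles are direct sums of line bundles.

Each line bundle is a difference of very ample ones. Hence $Z$ embeds, with positive codimension $j$, in a product $S=T\times\P^{N_1}\times\cdots\times\P^{N_l}$, so that the line bundles are pulled back from the projective spaces. Let $H$ be a high power of $\sO_T(1)\boxtimes\sO(1,\ldots,1)$. By the additivity in lemma~\ref{lem:Symbol}, $\la H^j\ra_S$ is a sum of terms $\nu(T_i\times Y)$, with $Y$ a product of linear subspaces of total dimension $n-i$. These terms vanish by step 2. Proposition~\ref{prop:Link} now gives $\nu(Z)+\nu(R)=0$, and so $\nu(Z)=0$.
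\end{proof}

\subsection{A lower bound}
The constructions of section~\ref{sec:Split} give an inequality in the other direction.

\begin{proposition}\label{prop:Lower}
Let $n\ge1$, and let $Y$ be a non-empty $n$-cycle over $\Spec k$. Then $\alpha\le[Y]$ for every $\alpha\in\sD_n(k)_{r_*}$.
\end{proposition}

\begin{proof}
Apply corollary~\ref{cor:Flag} with $i=0$. The scheme $Y_0$ is finite and non-empty, so $H$ and the bundles $E_1,\ldots,E_s$ are trivial on $Y_0$. Thus $\Gamma_0$ has trivial normal bundle, and lemma~\ref{lem:Trivial} gives $[\Gamma_0\times\P^1]\le[Y]$. Deforming $\Theta(Y_0)$ to $\Pi(Y_0)=Y_0\times\P^1$, we have $[\Gamma_0]=[Y_0\times I_{n-1}]$. By lemma~\ref{lem:DimZero}, this is a positive multiple of $[I_{n-1}]$. Therefore
\[
[I_n]\le[Y].
\]
In particular $[\P^1]\le[E]$, for $E$ the curve of lemma~\ref{lem:Curves}. Since $[\P^1]=[E]+[\P^1]$ by that lemma, we obtain
\begin{equation}\label{eqn:Two}
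2[\P^1]\le[\P^1].
\end{equation}
Multiplying by $I_{n-1}$ and iterating gives $N[I_n]\le[I_n]\le[Y]$ for all $N$. Now use proposition~\ref{prop:Bound}.
\end{proof}

\subsection{The relative case}
We say that a cycle $X$ {\em absorbs} a class $\alpha$ if $[X]+\alpha\le[X]$. The classes absorbed by $X$ form the kernel of a homomorphism to $\{0,\infty\}$. By \eqref{eqn:Two}, if $[\Gamma\times\P^1]\le[X]$, then $X$ absorbs $[\Gamma\times\P^1]$.

\begin{lemma}\label{lem:Absorb}
Let $X$ be smooth, projective and non-empty, of pure dimension $n\ge1$. Let $X_{n-1}\supset\cdots\supset X_0$ be a flag as in corollary~\ref{cor:Flag}, chosen smooth. In $\sD_n(X)$, $X$ absorbs every cycle whose map to $X$ factors through $X_{n-1}$.
\end{lemma}

\begin{proof}
Put $X_{-1}=\emptyset$. We show by induction on $i\le n-1$ that $X$ absorbs every cycle over $X_i$. By proposition~\ref{prop:Bound} for the target $X_i$ and the induction hypothesis, it suffices to treat $X_i\times I_{n-i}$.

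Take $\Gamma_i\subset X^{(i)}$ as in corollary~\ref{cor:Flag}, and let $Z\subset\Gamma_i$ be the inverse image of $X_{i-1}$. It is a Cartier divisor on $\Gamma_i$ with line bundle $H$. Let $\tilde X=\Bl_ZX^{(i)}$. By corollary~\ref{cor:Blowup}, $[\tilde X]\le[X]+[P]$ for a cycle $P$ over $X_{i-1}$. By induction, $[\tilde X]\le[X]$. The proper transform of $\Gamma_i$ in $\tilde X$ is a Cartier divisor isomorphic to $\Gamma_i$, with normal bundle $H(-Z)\cong\sO$. Lemma~\ref{lem:Trivial} gives $[\Gamma_i\times\P^1]\le[X]$, so $X$ absorbs $\Gamma_i\times\P^1$.

Now $\Gamma_i$ is equivalent over $X_i$ to the $(n-1-i)$-fold fiber power of $\Pi(X_i)$. Let $h$ be the section of $H$ defining $X_{i-1}$ in $X_i$. The elementary transformation $(a:p)\mapsto(ha:p)$ shows that $\Pi(X_i)$ and $X_i\times\P^1$ have a common blowup, with smooth centers lying over $X_{i-1}$. By corollary~\ref{cor:Blowup} and induction, such blowups do not affect the property of being absorbed. Replacing the factors $\Pi(X_i)$ with $X_i\times\P^1$ one at a time, we see that $X$ absorbs $X_i\times I_{n-i}$.
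\end{proof}

\begin{proposition}\label{prop:Absorb}
Let $T$ be a smooth projective variety. Let $X$ be smooth and projective of pure dimension $n>\dim T$, with a surjective morphism $X\to T$. Then $X$ absorbs every class in $\sD_n(T)$.
\end{proposition}

\begin{proof}
Let $X_{n-1}$ be as in lemma~\ref{lem:Absorb}. Each fiber of $X\to T$ has positive dimension, so $X_{n-1}\to T$ is surjective. By that lemma, $X$ absorbs each cycle whose map to $T$ lifts to $X_{n-1}$.

For $i\le\dim T$, define $\nu_i:\sD_i(T)\to\{0,\infty\}$ by setting $\nu_i(Z)=0$ exactly when $X$ absorbs $Z\times I_{n-i}$. We show by induction on $i$ that $\nu_i=0$. The result then follows from proposition~\ref{prop:Bound}, as $X$ absorbs all the terms of $J_n(T)$.

Suppose that $\nu_m=0$ for $m<i$. Then $\nu_i$ vanishes on two kinds of cycles.

\smallskip\noindent
(a) Ruled cycles. By \eqref{eqn:Ruled} and proposition~\ref{prop:Bound} for $\P^{i-m}$, these are bounded by multiples of $J_m(T)\times I_{i-m}$ with $m<i$.

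\smallskip\noindent
(b) Cycles whose map to $T$ factors through a smooth projective variety $Z$ of dimension less than $i$. These are bounded by multiples of $J_i(Z)$, whose terms have the form $Z_m\times I_{i-m}$ with $m<i$.

\smallskip
By proposition~\ref{prop:Bound} and induction, it is enough to show that $\nu_i(V)=0$ for each component $V$ of $T_i$. Choose a closed point of the generic fiber of $X_{n-1}\times_TV\to V$. Its residue field has the form $K=k(V)(\theta)$. Let $\delta=[K:k(V)]$. Choose a very ample line bundle $L$ on $V$ with a non-zero section whose divisor dominates the polar divisors of the coefficients of the minimal polynomial of $\theta$. Clearing denominators with this section gives an integral divisor
\[
C=\{x^\delta+c_1x^{\delta-1}y+\cdots+c_\delta y^\delta=0\},\qquad c_l\in H^0(V,L^{\otimes l}),
\]
with function field $K$, in the $\P^1$-bundle $\P\to V$ with coordinates $x,y$ of types $\sO,L^{-1}$. The bundle $\sO(1)$ on $\P$ is globally generated, and $\{x=0\}\cong V$. By (a), lemma~\ref{lem:Symbol} applies to $\nu_i$, and gives
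\[
\nu_i(C)=\la\sO(\delta)\ra_\P=\delta\,\la\sO(1)\ra_\P=\delta\,\nu_i(V).
\]

The choice of $K$ gives a rational map $C\dashrightarrow X_{n-1}$ over $T$. By Hironaka's theorems, it becomes a morphism on some $C'$ obtained from $C$ by blowing up a sequence of smooth, connected, nowhere dense centers. Blowing up the same centers in the ambient variety, we see that each intermediate scheme is an integral divisor in a smooth variety. By corollary~\ref{cor:Blowup} and (b), $\nu_i(C)=\nu_i(C')$. Since $C'$ lifts to $X_{n-1}$, we have $\nu_i(C')=0$. Hence $\nu_i(V)=0$.
\end{proof}

\section{The classification theorems}\label{sec:Main}

We can now remove the group completion from theorem~\ref{thm:Completion}.

\begin{theorem}\label{thm:Main}
Let $n\ge1$ and $r\ge0$. Consider pairs $(Y,E)$, with $Y$ a non-empty projective \lci $k$-scheme of pure dimension $n$ and $E$ a vector bundle of rank $r$ on $Y$.\\
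(1) The deformation classes of such pairs form a group under disjoint union. This group is $\omega_{n,r}(k)$; for $r=0$ it is $\L_n$.\\
(2) Two such pairs are deformation equivalent if and only if they have the same Chern numbers.
\end{theorem}

\begin{proof}
Let $\sD^\circ\subset\sD_n(k)_r$ be the semigroup of non-empty classes, and take $\alpha,\beta\in\sD^\circ$. By proposition~\ref{prop:Lower}, $\alpha+[I_n]\le\beta$. So the equation $\alpha+\gamma=\beta$ has a solution $\gamma\in\sD^\circ$. A non-empty commutative semigroup with this property is a group. The monoid $\sD_n(k)_r$ is obtained from the group $\sD^\circ$ by adjoining a new zero, so $\sD^\circ\to\sD_n(k)_r^+$ is an isomorphism. Both assertions now follow from theorem~\ref{thm:Completion}(2) and (C2).
\end{proof}

\begin{theorem}\label{thm:Relative}
Let $T$ be a smooth projective variety and let $n>\dim T$.\\
(1) Let $X\to T$ and $X'\to T$ be surjective morphisms, with $X$ and $X'$ smooth and projective of pure dimension $n$. They are deformation equivalent over $T$ if and only if they have the same class in $\Omega_n(T)$.\\
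(2) Every element of $\Omega_n(T)$ has the form $f_*(1_Y)$ for a single projective \lci scheme $f:Y\to T$.
\end{theorem}

\begin{proof}
By theorem~\ref{thm:Completion}(1), deformation equivalent cycles have the same class in $\Omega_n(T)$. Conversely, if the classes agree, the same theorem gives an $\alpha\in\sD_n(T)$ with $[X]+\alpha=[X']+\alpha$. By proposition~\ref{prop:Absorb}, there are classes $\beta,\beta'$ with
\[
[X]+\alpha+\beta=[X],\qquad [X']+\alpha+\beta'=[X'].
\]
Put $e=\alpha+\beta$ and $e'=\alpha+\beta'$. Then $[X']+e=[X]+e=[X]$ and $[X]+e'=[X']+e'=[X']$. Therefore
\[
[X']=[X]+e'=[X]+e+e'=[X']+e=[X],
\]
which proves (1).

For (2), take $X=T\times I_{n-\dim T}$. For each $\alpha\in\sD_n(T)$ there is a $\beta$ with $[X]+\alpha+\beta=[X]$, so $\beta=-\alpha$ in the group completion. Thus $\sD_n(T)\to\sD_n(T)^+\cong\Omega_n(T)$ is surjective.
\end{proof}

\begin{remarks}
(1) Chern numbers are constant in flat projective \lci families over any connected base. So the relation in theorem~\ref{thm:Main} is unchanged if one allows arbitrary connected bases of finite type over $k$.\\[3pt]
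(2) For $n=0$, lemma~\ref{lem:DimZero} shows that the length is a complete invariant. The classes form the monoid of natural numbers, so the hypothesis $n\ge1$ is needed in theorem~\ref{thm:Main}(1).\\[3pt]
(3) Normal crossing fibers do not suffice in theorem~\ref{thm:Main}, since the numbers $h^q(\sO)$ are constant in proper flat families with such fibers \cite{DJ}. For example, an abelian surface and $E\times\P^1$, with $E$ an elliptic curve, have the same Chern numbers but different $h^1(\sO)$.\\[3pt]
(4) The surjectivity hypothesis in theorem~\ref{thm:Relative} cannot be dropped. For $A$ ample on $Y$, the dimension of the image of $f:Y\to T$ is the largest $j$ with $f^*\sO_T(1)^j\cdot A^{n-j}>0$, so it is a deformation invariant. If $d=\dim T>0$ and $T$ has a rational point, the projection $T\times E\to T$ and a constant map $E^{d+1}\to T$ both have class zero, but they are not deformation equivalent.
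\end{remarks}

\end{document}
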